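\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\IND}{\mathbf 1}
\newcommand{\trel}{T_{\rm rel}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\im}{Im}

\title{Subpolynomial relaxation of the Swendsen-Wang dynamics\\ for the critical Ising model on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
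The \emph{Swendsen-Wang} dynamics was designed to reduce the slowing down of Monte Carlo simulations at a phase transition. Its performance there is measured by the \emph{dynamic critical exponent}~$z$. For the two-dimensional Ising model, simulations have mostly suggested a small positive value of~$z$, and only polynomial upper bounds on the relaxation time have been proved. We show that $z=0$: at the critical temperature, the relaxation time on the $L\times L$ torus is $O(L^\eps)$ for every $\eps>0$. Thus the Li-Sokal lower bound gives the correct exponent for this model. The same bound holds, in units of sweeps, for the Glauber dynamics of the critical random-cluster model with $q=2$. The proof reveals the edge configuration block by block, keeping a sparse set of pivotal edges hidden, and shows that a slowly relaxing observable would retain some of its variance to the end. The rate at which variance is lost is controlled by a sum rule for edge covariances that holds under arbitrary pinnings.
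\end{abstract}

\section{Introduction}

The ferromagnetic Ising model on a finite graph $G=(V,\mathbb E)$ at inverse temperature $\beta>0$ is the distribution on spin configurations $\sigma\in\{-1,1\}^V$ given by
\[
\mu(\sigma)\propto \exp\big(-\beta\,|\{\{v,w\}\in\mathbb E:\sigma_v\ne\sigma_w\}|\big).
\]
On $\Z^2$ it has a phase transition at $\beta_c=\ln(1+\sqrt2)$.

The \emph{Swendsen-Wang (SW) dynamics}~\cite{SW} is a reversible Markov chain for $\mu$. One step from $\sigma$ has two parts:
\begin{enumerate}
\item Declare each edge whose endpoints agree in $\sigma$ \emph{open}, independently with probability $p=1-e^{-\beta}$. All other edges are \emph{closed}. Call the result $\omega\in\{0,1\}^{\mathbb E}$.
\item Give each cluster of open edges a new, independent, uniform spin.
\end{enumerate}
When $\sigma\sim\mu$, the pair $(\sigma,\omega)$ has the Edwards-Sokal distribution~\cite{ES}, and $\omega$ has the random-cluster distribution with $q=2$. The Dirichlet form of the chain and its \emph{relaxation time}, or inverse spectral gap, are
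\[
\cD(f)=\E\var(f(\sigma)\mid\omega),\qquad \trel(SW)=\sup_f \var_\mu(f)/\cD(f).
\]

At high temperature the chain is well understood. Blanca, Caputo, Parisi, Sinclair and Vigoda~\cite{BCPSV} proved that it contracts entropy at a constant rate on squares of $\Z^2$ for every $\beta<\beta_c$. Their proof uses strong spatial mixing, which fails at $\beta_c$. Yet $\beta_c$ is the temperature for which the algorithm was invented. There one expects $\trel=L^{z+o(1)}$ in a system of side $L$, and the basic question is the value of the \emph{dynamic critical exponent}~$z$. We answer it for the planar Ising model.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C_\eps$ such that, for the Ising model on the torus $(\Z/L\Z)^2$ at $\beta=\beta_c$, we have $\trel(SW)\le C_\eps L^\eps$. In particular, $z=0$.
\end{theorem}

The relaxation time is not bounded. Li and Sokal~\cite{LiS} showed that it is at least of the order of the specific heat, which here grows like $\log L$~\cite{FF}. Theorem~\ref{thm:main} says that their bound has the right exponent.

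Earlier upper bounds were polynomial. The first follows from the theorem of Lubetzky and Sly~\cite{LuS} on the critical Glauber dynamics and Ullrich's comparison inequalities~\cite{Ullrich}; see also~\cite{GL,GJ}. The comparison was recently sharpened in~\cite{BGPZ}, but this route cannot give a subpolynomial bound, because the Glauber dynamics needs order $L^{7/4}$ sweeps or more~\cite{LuS}. The work of Feng, Guo and Zhang~\cite{FGZ} on general graphs gives $\trel(SW)=O(L^4)$, again through~\cite{Ullrich}. Sharp results at criticality were known in settings without lattice geometry, such as the complete graph~\cite{LNNP}.

The answer was not clear from simulations. Swendsen and Wang estimated $z\approx0.35$, and later work lowered this to about $0.14$~\cite{Deng}. Logarithmic growth was proposed in~\cite{HB}, and the data do not separate a small power from a power of $\log L$~\cite{Salas}. The large studies~\cite{Deng,GOPS} judged that the Li-Sokal bound is probably not sharp in two dimensions. Ossola and Sokal~\cite{OS} conjectured that $z$ is at least the scaling dimension of the spin, which is $1/8$ here. Theorem~\ref{thm:main} disproves this conjecture.

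\subsection{A local Poincar\'e inequality}

From now on $\beta=\beta_c$. Let $\La_\rho(x)=x+[-\rho,\rho]^2$ and $\La_\rho=\La_\rho(0)$; the same symbols denote the edge sets of these boxes. For a box or union of boxes $\La$, let $\sigma^\La$ be the spins at all vertices not in the interior of $\La$, and put
\[
\var_\La(f)=\E\var(f\mid\sigma^\La),\qquad \cD_\La(f)=\E\var(f\mid\omega,\sigma^\La).
\]
Both quantities increase with $\La$, and $\cD_\La\le\cD$.

\begin{definition}
For $\ell$ a power of two, let $T(\ell)$ be the least $T\ge1$ such that $\var_{\La_\ell}(f)\le T\,\cD_{\La_{100\ell}}(f)$ for all $f$ and all spin boundary conditions on $\La_{100\ell}$.
\end{definition}

Theorem~\ref{thm:main} follows easily from the next statement.

\begin{theorem}\label{thm:local}
For every $\eps>0$ there is $C_\eps$ such that $T(\ell)\le C_\eps\ell^\eps$.
\end{theorem}

The usual recursion over scales loses a constant factor at each step and so gives a polynomial bound. Our main lemma is a recursion in which the smaller scales have an arbitrarily small coefficient.

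\begin{lemma}\label{lem:main}
Fix $\alpha,\zeta\in(0,1)$. There are $J$ and $C$ such that, for every large power of two $\ell$, every finite connected subgraph $\Omega\supset\La_{4\ell}$ of $\Z^2$ with free boundary condition, and every $f$,
\begin{equation}\label{eq:main}
\var_{\La_\ell}(f)\le\alpha\|f\|_\infty^2+\Theta(\ell)\,\cD(f),\qquad\text{where}\quad \Theta(\ell)=C+\alpha\sum_{j=10}^J2^{\zeta j}\,T(2^{-j}\ell).
\end{equation}
\end{lemma}

\subsection{Revealing all edges but a few}

Suppose that $T$ grows like a power. Then there is a bounded function $f$ with variance of order one and tiny Dirichlet form, which changes only by $2^{-\zeta j}$ in mean square when boxes of radius $2^{-j}\ell$ are resampled. We cut the lattice into blocks of side $2^{-J}\ell$ and reveal $\omega$ in each block at an independent uniform time in $[0,1]$. In each block at most one pivotal edge, called its \emph{switch}, stays hidden. Let $a(u)$ be the expected variance of $f$ that remains at time $u$.

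At time $1$ only boundedly many edges are hidden, so $a(1)=O(\cD(f))$ is tiny. On the other hand, we show that each length scale contributes $O(1)$ to the rate at which variance is lost. Only $O(\log(1/a))$ scales matter for $f$, so in effect
\[
-a'(u)\le C\,a(u)\log(1/a(u)).
\]
A solution of this inequality cannot come arbitrarily close to zero in unit time. This is the contradiction that proves Lemma~\ref{lem:main}.

The bound $O(1)$ per scale is where the Ising model is special. It comes from a \emph{sum rule} (Lemma~\ref{lem:sumrule}), which bounds $\sum_f\cov(\omega_e,\omega_f)^2$ whatever edges have been pinned. The terms of this sum are bounded by areas of quadrilaterals that all have the same orientation. The sum rule sees only edges that are still hidden. The switches ensure that, at all times, the influence of a whole block is controlled by the influence of hidden edges nearby.

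Several ideas come from earlier work. Tracking variance along a random sequence of pinnings is the method of spectral independence and localization schemes~\cite{ALO,CE}; an edge-revealing scheme is used in~\cite{CJMYZ} for the SW dynamics in an external field. The sum rule uses Smirnov's fermionic observable~\cite{Smirnov}, and the quadrilaterals are those of Chelkak's s-embeddings~\cite{Chelkak}, whose dependence on the couplings was studied by Mahfouf~\cite{Mahfouf}. Our treatment of influences and pivotal edges draws on~\cite{DM,GPS}.

\subsection{Further results}

Theorem~\ref{thm:main} also determines the dynamic exponent of the standard local chain for the random-cluster model. The previous bound was $O(L^4)$~\cite{FGZ}, and $\Omega(L^2)$ is trivial.

\begin{corollary}\label{cor:rc}
The single-edge heat-bath dynamics for the critical random-cluster model with $q=2$ on $(\Z/L\Z)^2$ has relaxation time $L^{2+o(1)}$.
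\end{corollary}

It also follows that the SW dynamics mixes in $L^{o(1)}$ steps from any initial distribution with density at most $\exp(L^{o(1)})$. Two questions remain open. We do not obtain a polylogarithmic bound on $\trel$. And for the mixing time from the worst initial state we get only the bound $L^{2+o(1)}$ that the spectral gap implies.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:background} collects known estimates and basic facts about influences. Section~\ref{sec:reduction} derives the theorems from Lemma~\ref{lem:main}. Section~\ref{sec:reveal} proves Lemma~\ref{lem:main} from two estimates on the revealed environment. One of them is proved in Section~\ref{sec:second}, using the fermionic bounds of Section~\ref{sec:fermions}. The other is proved in Section~\ref{sec:switch}.

\section{Background}\label{sec:background}

The letters $c,C$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated. We write $a\asymp b$ for $cb\le a\le Cb$. Distances are in the sup norm.

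\subsection{Networks and crossing estimates}

A \emph{network} is a finite connected subgraph $\Omega$ of $\Z^2$ in which some edges are \emph{pinned} open or closed. The other edges are \emph{active}. Its measure $\phi$ is the critical random-cluster measure on $\Omega$, with weights $\sqrt2^{\,|\omega|}2^{\#\text{clusters}}$, conditioned on the pins. It satisfies the FKG inequality and increases with the pins. Coloring the clusters gives a ferromagnetic Ising model, in which edges pinned open are contracted and edges pinned closed are deleted. A region is \emph{clear} if all its edges belong to $\Omega$ and are active.

We use the following results of Chelkak, Duminil-Copin and Hongler~\cite{CDH} (Theorems 1.1 and 1.3, Corollaries 1.4 and 1.5) and their standard consequences.
\begin{itemize}
\item[(F1)] \emph{Crossings.} In a clear topological rectangle whose extremal length is bounded above and below, open and dual crossings have probability bounded below, for all boundary conditions.
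\item[(F2)] \emph{Mixing.} If a set of diameter at most $\rho$ has a clear $\rho/K$-neighborhood, then conditioning on the edges outside that neighborhood changes the law of $\omega$ on the set by a factor at most $C(K)$.
\item[(F3)] \emph{Arms.} Let $\pi_k(\rho,R)$ be the probability of $k$ arms of alternating types across a clear annulus $\La_R\setminus\La_\rho$, and let $\pi_4(R)=\pi_4(1,R)$. Then $\pi_4$ is quasi-multiplicative, and prescribing separated landing intervals for the arms costs a constant factor. The five-arm exponent and the half-plane three-arm exponent equal $2$. Hence $\pi_4(\rho,R)\ge c(\rho/R)^{2-c}$ and $\pi_6(\rho,R)\le C(\rho/R)^{2+c}$.
\end{itemize}

Mixing for spins follows from an inequality of Ding, Song and Sun~\cite[Corollary 1.3]{DSS}: in a ferromagnetic Ising model with arbitrary external fields, possibly infinite, $\cov(\sigma_v,\sigma_w)$ is at most the zero-field correlation of $\sigma_v$ and $\sigma_w$.

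\begin{lemma}\label{lem:spinmix}
Let $V_1,V_2$ be disjoint vertex sets. Suppose that, when each is wired, they are connected with probability at most $1-\eta$. Then, conditionally on any other spins, changing $\sigma_{V_2}$ changes the law of $\sigma_{V_1}$ by a factor at most $C(\eta)$.
\end{lemma}
\begin{proof}
By the FKG lattice condition, the cross-ratio of the joint law of $(\sigma_{V_1},\sigma_{V_2})$ is largest at the constant configurations. So we may merge each $V_i$ into one vertex. The cross-ratio is then $e^{4I}$, where $I$ is the effective coupling of the two vertices. Add fields at these vertices that make both unbiased. Their covariance becomes $\tanh I$, so $\tanh I\le1-\eta$ by~\cite{DSS}.
\end{proof}

By (F1) and FKG, the hypothesis holds with $\eta=\eta(K)$ for sets at distance at least $\rho/K$ in a box or torus of side $\rho$ without pins.

\subsection{Influences}

For an edge set $S$, let $\phi^{S,1}$ and $\phi^{S,0}$ be the measures with all of $S$ pinned open and closed, respectively. \emph{These pins override any earlier pins in $S$.} For an increasing function $g$ and disjoint edge sets $S,S'$, define
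\[
D_g(S)=\phi^{S,1}(g)-\phi^{S,0}(g),\qquad \Xi(S,S')=\log\frac{Z^{11}Z^{00}}{Z^{10}Z^{01}},
\]
where $Z^{ab}$ is the partition function with $S$ pinned to $a$ and $S'$ pinned to $b$. We write $D_e$ for $D_{\omega_e}$, and identify events with their indicators. By FKG, $D_g$ and $\Xi$ are nonnegative and increase with the sets involved.

Both can be split into single edges. Order $S$. For $f\in S$, let the superscript $(f)$ refer to the network in which $f$ is active, earlier edges of $S$ are open and later ones are closed. Since the odds of an active edge lie in $[1/\sqrt2,\sqrt2]$, telescoping gives
\begin{equation}\label{eq:split}
\Xi(S,S')\asymp\sum_{f\in S}D_f^{(f)}(S'),\qquad D_g(S)\asymp\sum_{f\in S}\cov^{(f)}(g,\omega_f).
\end{equation}

\begin{lemma}\label{lem:infl}
Let $g$ be increasing.
\begin{enumerate}
\item[(a)] If edges are revealed one at a time in an adaptive order and pinned to their values, then $D_g(S)$ is a supermartingale.
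\item[(b)] If $0\le h\le1$ depends only on the edges in $S_1\cup\dots\cup S_m$, then $|\cov(g,h)|\le\sum_iD_g(S_i)$.
\item[(c)] Let $O$ and $O^*$ be the events that a given annulus contains an open, respectively dual, circuit around its hole. If the annulus separates $S$ from an edge $e$ and from $S'$, then
\[
D_e(S)\le\frac{|\cov(\omega_e,O)|}{\phi(O)}+\frac{|\cov(\omega_e,O^*)|}{\phi(O^*)},\qquad
\Xi(S,S')\le\log\frac{\phi^{S,1}(O)}{\phi^{S,0}(O)}+\log\frac{\phi^{S,0}(O^*)}{\phi^{S,1}(O^*)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Revealing an edge of $S$ has no effect. For $f\notin S$, the quantity $\phi^{S,1}(g\mid\omega_f)$ increases with $\omega_f$, and $\phi(\omega_f)\le\phi^{S,1}(\omega_f)$. So $\phi^{S,1}(g)$ is a supermartingale. Likewise $\phi^{S,0}(g)$ is a submartingale.

(b) Reveal $S_1,\dots,S_m$ in turn. The covariance is at most the expected absolute change in the mean of $g$. Step $i$ changes this mean by at most the current value of $D_g(S_i)$. Now apply (a).

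(c) Condition on the open circuit nearest to $S$. Beyond it, the law is the one obtained by opening all edges on the side of $S$. Hence $\phi(\omega_e\mid O)\ge\phi^{S,1}(\omega_e)$. Together with the dual statement, this gives the first bound. For the second, condition on the open circuit nearest to $S'$. The density of $\phi^{S,1}$ with respect to $\phi^{S,0}$ off $S$ is increasing, so $\phi^{S,1}(O)/\phi^{S,0}(O)\ge\lambda Z^{11}/Z^{01}$, where $\lambda$ is the ratio of the two normalizing constants. Dually, $\phi^{S,1}(O^*)/\phi^{S,0}(O^*)\le\lambda Z^{10}/Z^{00}$.
\end{proof}

An edge also affects a distant region directly, by changing which vertices there are connected. The next lemma bounds this effect.

\begin{lemma}\label{lem:connect}
Let $\cA$ be an annulus that is crossed by an open path with probability at most $1/16$, whatever the states of the edges outside it. Let $f$ be an active edge on one side of $\cA$, the near side, and let $S$ consist of $\cA$ and the far side. Let $\pi$ record which crossing clusters of $\omega_\cA$ are joined through $\cA$ and the near side. If $|U|\le1$ is a function of $(\omega_S,\pi)$, then $|\cov(\omega_f,U)|\le CD_f(S)$.
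\end{lemma}
\begin{proof}
Let $k$ be the number of crossing clusters. Explore them one at a time. Each further one occurs with conditional probability at most $1/8$, the factor $2$ allowing for the two boundaries being joined. So $\phi(k\ge i)\le8^{-i}$.

The conditional means of $\omega_f$ and $U$ given $\omega_S$ have covariance at most $D_f(S)$ in absolute value. Now fix $\omega_S$. Let $\phi'$ be the law of the near side when the far side is closed instead. The true law is $\phi'$ tilted by a function of $\pi$ with values in $[1,2^k]$. Thus $m=\phi'(\omega_f\mid\pi)-\phi'(\omega_f)$ satisfies $|\cov(\omega_f,U\mid\omega_S)|\le2^{k+1}\phi'(|m|)$. Let $I_{ij}$ indicate that clusters $i$ and $j$ are joined in $\pi$. The function $2\sum I_{ij}-\operatorname{sign}m$ is increasing, so FKG gives
\[
\phi'(|m|)=\cov_{\phi'}(\omega_f,\operatorname{sign}m)\le2\sum_{i<j}\cov_{\phi'}(\omega_f,I_{ij}).
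\]
Wiring $i$ to $j$ tilts $\phi'$ by $1+I_{ij}$ and changes the mean of $\omega_f$ by at most $D_f(S)$. So each covariance on the right is at most $2D_f(S)$. Finally, $\phi(k^22^k)\le C$.
\end{proof}

\subsection{Good annuli}

\begin{definition}
The annulus $\La_{8\rho}(x)\setminus\La_\rho(x)$ is \emph{$M$-good} in a network if the events $O$ and $O^*$ for $\La_{4\rho}(x)\setminus\La_{2\rho}(x)$ both have probability at least $1/M$, whatever the states of the edges outside $\La_{8\rho}(x)\setminus\La_\rho(x)$.
\end{definition}

For an edge set $S$ in a box $\La$, let $\delta(S,\La)=\min\{1,\Xi(S,\La^c)\}$. This depends only on the pins in $\La\setminus S$. Let $\kappa(S,\La)$ be the largest correlation between a function of $\omega_S$ and a function of the spins on $\partial\La$. Both quantities decrease as $\La$ grows.

\begin{lemma}\label{lem:contract}
For all $M$ and $\gamma>0$ there is $g$ with the following property. If $S\subset\La\subset\La'$, and $g$ disjoint $M$-good annuli in $\La'$ surround $\La$, then $\delta(S,\La')$ and $\kappa(S,\La')$ are at most $\gamma\,\delta(S,\La)$.
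\end{lemma}
\begin{proof}
By Lemma~\ref{lem:infl}(c), the value of $\Xi$ between $S$ and the outside of the first annulus is at most $2\log M$, hence at most $C(M)\delta(S,\La)$. Next consider one edge $f$ inside a good annulus. Even with the outside closed, $O$ occurs with probability at least $1/M$, and then $f$ is at least as likely to be open as with the outside open. So passing from the inner to the outer boundary multiplies $D_f$ of the exterior by at most $1-1/M$. By~\eqref{eq:split}, this proves the claim for $\delta$.

It now suffices to show that $\kappa(S,\La')\le C(M)\delta(S,\La)$ for large $g$. All annuli but the last lie in an annulus $\cA$ to which Lemma~\ref{lem:connect} applies. Let $\tau$ be the spins on its outer boundary. Given $\omega$, the law of $\tau$ depends on the edges inside $\cA$ only through $\pi$. By Lemma~\ref{lem:connect} and~\eqref{eq:split}, any two states of $S$ give laws of $\tau$ within total variation distance $C\delta(S,\La)$. By Lemma~\ref{lem:spinmix} for the last annulus, the law of $\sigma_{\partial\La'}$ given $\tau$ is at most $C(M)$ times its unconditional law. So conditioning on $\omega_S$ changes the law of $\sigma_{\partial\La'}$ by a factor $1+O_M(\delta(S,\La))$.
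\end{proof}

\section{The recursion implies fast relaxation: proof of Theorems~\ref{thm:main} and~\ref{thm:local}}\label{sec:reduction}

In this section we assume Lemma~\ref{lem:main}. For $\rho$ a power of two, split the boxes $\La_\rho(v)$, $v\in\rho\Z^2$, into $n_0=10^6$ \emph{families} according to $v$ modulo $1000\rho$. For a finite set $F$ of boxes from one family, let $\Pi_Ff=\E[f\mid\sigma^F]$.

\begin{lemma}\label{lem:parallel}
If $\La$ contains $\La_{100\rho}(v)$ for every box $\La_\rho(v)$ in $F$, then $\|f-\Pi_Ff\|_2^2\le T(\rho)\cD_\La(f)$.
\end{lemma}
\begin{proof}
Condition on the spins off the interiors of the boxes $\La_{100\rho}(v)$. These boxes become independent. In each, let $P_v$ be the SW kernel, and let $\Pi_v$ resample the central box. Then $0\le P_v\le I-(I-\Pi_v)/T(\rho)$ as quadratic forms. Taking tensor products gives $\bigotimes P_v\le I-(I-\Pi_F)/T(\rho)$. The Dirichlet form of $\bigotimes P_v$, averaged over the conditioning, is at most $\cD_\La$.
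\end{proof}

Suppose that a rectangle or torus is the union of two blocks whose overlaps have width comparable to its side. By Lemma~\ref{lem:spinmix}, the maximal correlation between the two parts outside the overlap is at most $1-c$. So the variance is at most $C$ times the sum of the two block variances. Repeating this a bounded number of times gives
\begin{equation}\label{eq:blocks}
\var_{\La_{20\ell}}(f)\le C_0\max_{x\in\La_{20\ell}}\var_{\La_{\ell/2}(x)}(f).
\end{equation}
In the same way, $\var_\mu(f)\le C\max_x\var_{\La_\ell(x)}(f)$ on the torus when $L/800\le\ell\le L/400$.

Next we remove from Lemma~\ref{lem:main} the free boundary condition and the sup norm.

\begin{lemma}\label{lem:unbounded}
Fix $\alpha,\zeta\in(0,1)$. For suitable $J$ and $C$ in the definition of $\Theta$, all large $\ell$, all spin boundary conditions and all $f$,
\[
\var_{\La_\ell}(f)\le\alpha\var_{\La_{20\ell}}(f)+\Theta(\ell)\,\cD_{\La_{20\ell}}(f).
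\]
\end{lemma}
\begin{proof}
\emph{Step 1: \eqref{eq:main} holds on $\La_{10\ell}$ with any spin boundary condition.}
Let $O^*$ be the event of a dual circuit in $\La_{8\ell}\setminus\La_{4\ell}$. Then $\Pr(O^*\mid\sigma)$ depends only on the spins in this annulus. By Corollary~\ref{cor:good}(b) below and Lemma~\ref{lem:spinmix}, there is $c_1=c_1(\alpha)$ such that $\Pr(O^*\mid\sigma)\ge c_1$ with probability at least $1-\alpha/2$. Hence
\[
\var_{\La_\ell}(f)\le\tfrac\alpha2\|f\|_\infty^2+c_1^{-1}\,\E\big[\IND_{O^*}\var(f\mid\sigma^{\La_\ell})\big].
\]
Condition on the outermost dual circuit and on all spins and edges outside it. Inside we have the free measure on some $\Omega\supset\La_{4\ell}$. Apply Lemma~\ref{lem:main} there with $c_1\alpha/2$ in place of $\alpha$, and average. The extra conditioning can only lower the Dirichlet form.

\emph{Step 2: truncation.}
Fix the boundary condition on $\La_{20\ell}$ and let $\E f=0$. Choose $j_0\ge10$ with $4n_0^2\le\alpha2^{\zeta j_0}$, and let $\rho=2^{-j_0}\ell$. Let $F_1,\dots,F_{n_0}$ be the families of boxes of radius $\rho$ centered in $\La_{11\ell}$, and let $\Pi=\Pi_{F_{n_0}}\cdots\Pi_{F_1}$. By Lemma~\ref{lem:parallel},
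\[
\|f-\Pi f\|_2^2\le n_0^2\,T(\rho)\,\cD_{\La_{20\ell}}(f).
\]

Call $G\ge0$ \emph{flat} on a vertex set $V_0$ if changing the spins in $V_0$ changes $G$ by a factor at most $C(j_0)$. Let $V_0^-$ be the set of vertices at distance more than $\rho/(4n_0)$ from the complement of $V_0$. If $G$ is flat on $V_0$, then $\Pi_FG$ is flat on the union of $V_0^-$ and the interiors of the boxes of $F$. Indeed, by Lemma~\ref{lem:spinmix}, changing spins in $V_0^-$ changes the law of the resampled spins outside $V_0$ by a bounded factor. Every vertex of $\La_{10\ell}$ lies at depth at least $\rho/2$ in some box, so $\Pi(f^2)$ is flat on $\La_{10\ell}$. Therefore
\[
(\Pi f)^2\le\Pi(f^2)\le H^2:=C(j_0)\,\E[\Pi(f^2)\mid\sigma^{\La_{10\ell}}],\qquad \E H^2=C(j_0)\var_{\La_{20\ell}}(f).
\]
Let $\bar f$ be $f$ truncated to $[-H,H]$. Then $\|f-\bar f\|_2\le\|f-\Pi f\|_2$ and $\cD_{\La_{10\ell}}(\bar f)\le\cD_{\La_{20\ell}}(f)$. Apply Step~1 to $\bar f$ for each value of $\sigma^{\La_{10\ell}}$, with $\alpha/(4C(j_0))$ in place of $\alpha$. The lemma follows from $\var_{\La_\ell}(f)\le2\|f-\bar f\|_2^2+2\var_{\La_\ell}(\bar f)$, after increasing $J$ to at least $j_0$.
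\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\zeta=\eps/2<1$. Choose $\alpha$ with $C_0\alpha\le1/2$ and $\alpha\sum_{j\ge 0}2^{-\zeta j}\le1/4$. Let Lemma~\ref{lem:unbounded} hold for $\ell>\ell_0$. Each $T(\ell)$ is finite, since all edges are closed with positive probability. Let $\ell>\ell_0$, and suppose that $T(\ell')\le C_*\ell'^{\,2\zeta}$ for all $\ell'<\ell$. Then $\Theta(\ell')\le C+C_*\ell^{2\zeta}/4$ for $\ell_0<\ell'\le\ell$.

Put $\ell_i=2^{-i}\ell$, and let $v_i$ be the maximum of $\var_{\La_{\ell_i}(x)}(f)$ over $x\in\La_{40(\ell-\ell_i)}$. By Lemma~\ref{lem:unbounded} and~\eqref{eq:blocks},
\[
v_i\le\tfrac12v_{i+1}+(C+C_*\ell^{2\zeta}/4)\,\cD_{\La_{100\ell}}(f)\qquad\text{for }\ell_i>\ell_0.
\]
When $\ell_i=\ell_0$ we have $v_i\le T(\ell_0)\cD_{\La_{100\ell}}(f)$. Hence $T(\ell)\le2C+T(\ell_0)+C_*\ell^{2\zeta}/2$. For large $C_*$ this closes the induction.
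\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:rc}]
Take a power of two $\ell\in[L/800,L/400]$. The torus version of~\eqref{eq:blocks} gives $\var_\mu(f)\le CT(\ell)\cD(f)$, which proves the theorem. The SW chains on spins and on edges have the same nonzero eigenvalues, and the edges are independent given $\sigma$. So for a function $g$ of $\omega$,
\[
\var(g)\le\trel(SW)\,\E\var(g\mid\sigma)\le\trel(SW)\sum_e\E\var(g\mid\omega_{\mathbb E\setminus e}).
\]
The last sum is $2L^2$ times the heat-bath Dirichlet form.
\end{proof}

\section{Revealing the edges: proof of Lemma~\ref{lem:main}}\label{sec:reveal}

\subsection{Blocks and switches}

Let $(\sigma,\omega)$ be sampled on $\Omega$ with free boundary condition. Let $r$ be a power of two that exceeds a large absolute constant. For $x\in r\Z^2$, the \emph{block} at $x$ is $B_x=\La_{r/2+w_x}(x)$, where the \emph{sizes} $w_x$ are independent and uniform in $\{0,\dots,\lfloor r/10\rfloor\}$. The blocks cover all edges. \emph{Mark} each edge of $\La_{r/10}(x)$ independently with probability $\eps_0/(r^2\pi_4(r))$, where $\eps_0$ is a small absolute constant fixed in Section~\ref{sec:switch}.

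Let $A_4(e,d)$ be the event that four alternating arms run from the endpoints of $e$ and of its dual edge to distance $d$, without using $e$. To \emph{reveal} $B_x$, go through its marked edges in a fixed order, skipping those already read. For the current edge $e$, read the other edges in growing boxes around $e$, until $A_4(e,d)$ fails or $d$ reaches $r/10$. If $A_4(e,r/10)$ holds, stop the search and call $e$ the \emph{switch} of the block. Finally, read every edge of $B_x$ except the switch, if there is one.

No block reads a switch. So changing the state of a switch does not change which edges are switches.

A \emph{pattern} is a set of blocks. Revealing them and pinning the edges that were read gives a random network $Y$, the \emph{environment}. We regard the pattern, marks and sizes as part of $Y$. The edges are read adaptively, so the conditional law of $(\sigma,\omega)$ given $Y$ is the measure of the network $Y$, and Lemma~\ref{lem:infl}(a) applies. Blocks outside the pattern are \emph{hidden}.

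The first property of the switches is that they can create circuits. It is proved in Section~\ref{sec:switch}.

\begin{lemma}\label{lem:switch}
For every $\eta>0$ there are $c(\eta),K(\eta)>0$ such that the following holds when $\rho\ge Kr$ and $\La_{4\rho}(x)\subset\Omega$. Let $0\le h\le1$ be a function of $\omega$, the marks and the sizes. Suppose that opening a switch in $\La_{2\rho}(x)\setminus\La_\rho(x)$ never lowers $h$ by more than a factor $2$. If $\E h\ge\eta$, then $\E[h\IND_O]\ge c(\eta)$, where $O$ refers to this annulus. The same holds with closing in place of opening and $O^*$ in place of $O$.
\end{lemma}

\begin{corollary}\label{cor:good}
For every $\eta>0$ there are $M$ and $K$ such that, if $\rho\ge Kr$ and $\La_{16\rho}(x)\subset\Omega$, then:
\begin{enumerate}
\item[(a)] for every pattern, $\La_{8\rho}(x)\setminus\La_\rho(x)$ is $M$-good in $Y$ with probability at least $1-\eta$;
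\item[(b)] for the annulus $\La_{2\rho}(x)\setminus\La_\rho(x)$, we have $\Pr(O^*\mid\sigma)\ge1/M$ with probability at least $1-\eta$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Let $h$ indicate that $O$ has probability less than $1/M$ in $Y$ when all edges outside the annulus are closed. This function does not depend on the states of the switches. Suppose that $\E h\ge\eta/2$. Apply Lemma~\ref{lem:switch} to the three dyadic subannuli in turn. With probability at least $c(\eta)$, we have $h=1$, an open circuit in the middle subannulus, and dual circuits in the other two. Conditioning on $Y$ and on the two dual circuits shows that this probability is at most $1/M$. This is a contradiction for large $M$. The argument for $O^*$ is dual.

(b) Let $G=\{\Pr(O^*\mid\sigma)<1/M\}$ and $h=\Pr(G\mid\omega)$. Closing an edge lowers $h$ by a factor at most $2$. So $\Pr(G)\ge\eta$ would give $c(\eta)\le\Pr(G\cap O^*)\le1/M$.
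\end{proof}

In the network $Y$, write $\delta_x(\rho)=\delta(\La_r(x),\La_\rho(x))$ and $\kappa_x(\rho)=\kappa(\La_r(x),\La_\rho(x))$. Note that $\delta_x(\rho)$ does not depend on whether $B_x$ is hidden. The second property is the key estimate. It is proved in Section~\ref{sec:second}.

\begin{lemma}\label{lem:second}
For every pattern, every $R\ge r$ and every $v$ with $\La_{4R}(v)\subset\Omega$,
\[
\sum_{x\in r\Z^2\cap\La_R(v)}\E\,\delta_x(R)^2\le C.
\]
\end{lemma}

\subsection{The loss of variance}

Let $r=2^{-J}\ell$. At time $0$, reveal the blocks centered in $\La_{3\ell}\setminus\La_{2\ell}$, and read all edges that lie in no block centered in $\La_{3\ell}$. Reveal each block centered in $\La_{2\ell}$ at an independent uniform time in $[0,1]$. Let $Y_u$ be the network at time $u$, and let $\theta=1-u$.

Fix $10\le j\le J-2$. Put $\rho_0=2^{-j}\ell/4$ and $\rho_{xy}=\max\{\rho_0,|x-y|/10^4\}$. Let $\psi(t)=\min\{t^2/\theta,t\}$. With $x,y$ ranging over the centers of hidden blocks, define
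\[
\Gamma=\max_x\sum_y\psi\big(\kappa_y(\rho_{xy})\big),\qquad \Delta=\frac1\theta\sum_x\kappa_x(\rho_0)^2\,\IND\{\kappa_x(\rho_0)>\theta\}.
\]

\begin{lemma}\label{lem:rate}
We have $\E(\Gamma-Cj)_+\le2^{-j}$ for all $u$. For fixed $j$, we have $\int_0^1\E\Delta\,du\to0$ as $J\to\infty$, uniformly in $r$ and $\Omega$.
\end{lemma}

We first show how this gives the main lemma.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Normalize $f$ so that $\|f\|_\infty^2+\sum_{j=10}^J2^{\zeta j}T(2^{-j}\ell)\cD(f)=1$. It suffices to show that, for a suitable $J$, the inequality $\var_{\La_\ell}(f)\ge\alpha$ implies $\cD(f)\ge c(\alpha,\zeta)$.

Let $a(u)=\E\var(f\mid Y_u)$. Given $\sigma^{\La_\ell}$, the network $Y_0$ is independent of the remaining spins. So $a(0)\ge\alpha$. For a function $G$ and a hidden block $B_x$, let $h_x(G)$ be the change in $\E[G\mid Y_u]$ caused by revealing $B_x$. Given $Y_u$, it is a centered function of the edges in $\La_r(x)$. Let $L_x(G)=\E[h_x(G)^2\mid Y_u]$. Russo's formula gives
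\begin{equation}\label{eq:russo}
-\frac d{du}\E\var(G\mid Y_u)=\frac1\theta\,\E\sum_{x\text{ hidden}}L_x(G).
\end{equation}

Fix $j$. Let $F_1,\dots,F_{n_0}$ be the families of boxes of radius $2^{-j}\ell$ centered in $\La_{3\ell}$, and let $f_i=\Pi_{F_i}f$. Then $|f_i|\le1$, and $\|f-f_i\|_2^2\le2^{-\zeta j}$ by Lemma~\ref{lem:parallel}. Assign to each $x$ an index $i$ such that $\La_{\rho_0}(x)$ lies in a box of $F_i$. We use
\[
L_x(f)\le2L_x(f_i)+2L_x(f-f_i).
\]
By~\eqref{eq:russo}, the second terms contribute at most $2n_02^{-\zeta j}$ to the total decrease of $a$. Also $L_x(f_i)\le\kappa_x(\rho_0)^2$, so the first terms with $\kappa_x(\rho_0)>\theta$ contribute at most $2\E\Delta$ to $-a'(u)$.

Now condition on $Y_u$, fix $i$, and let $x,y$ range over the other hidden blocks with index $i$. Let $\tilde h_x$ be the conditional expectation of $h_x(f_i)$ given the spins on $\partial\La_{\rho_0}(x)$. By the Markov property, $L_x:=L_x(f_i)=\cov(f_i,\tilde h_x)$. Moreover,
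\[
|\cov(\tilde h_x,\tilde h_y)|\le\kappa_x(\rho_{xy})\kappa_y(\rho_{xy})\sqrt{L_xL_y}\le\tfrac12\big(\kappa_y(\rho_{xy})^2L_x+\kappa_x(\rho_{xy})^2L_y\big).
\]
For $\rho_{xy}=\rho_0$ the first inequality is Cauchy-Schwarz. Otherwise the two boxes of radius $\rho_{xy}$ are disjoint, and we first condition on the spins on their boundaries. Summing gives $\var(\sum\tilde h_x)\le\theta\Gamma\sum L_x$. By Cauchy-Schwarz,
\[
\frac1\theta\sum_xL_x\le\Gamma\var(f_i\mid Y_u).
\]
Since $\E\var(f_i\mid Y_u)\le2a(u)+2\cdot2^{-\zeta j}$, Lemma~\ref{lem:rate} yields, for $u<u'$,
\[
a(u)-a(u')\le Cj(u'-u)\big(a(u)+2^{-\zeta j}\big)+C2^{-\zeta j}+o(1),
\]
where $o(1)\to0$ as $J\to\infty$ with $j$ fixed.

Suppose that $a(u)\ge2^{-k}$. Take $j=j_k=\lceil(k+C')/\zeta\rceil$ with $C'$ a large constant. If $J$ is large, then $a$ stays above $2^{-k-1}$ for a further time $c/j_k$. Since $\sum_k1/j_k=\infty$, a number of such steps that depends only on $\alpha$ and $\zeta$ brings us to time $1$. Fix $J$ large enough for these steps. Then $a(1)\ge c(\alpha,\zeta)$.

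It remains to bound $a(1)$ from above. With $g=\E[f\mid\omega]$ we have $a(1)=\cD(f)+\E\var(g\mid Y_1)$. Opening a closed edge $vw$ changes $g(\omega)$ by $0$ if $v$ and $w$ are connected, and by $\E[f\sigma_v\sigma_w\mid\omega]$ otherwise. The square of this change is at most $\var(f\mid\omega)$. The network $Y_1$ has at most $C4^J$ active edges, and each of its configurations has probability at least $c(J)$. So $a(1)\le C(J)\cD(f)$, and $\cD(f)\ge c(\alpha,\zeta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rate}}

All boxes in this proof lie in $\La_{5\ell/2}$. The variables $\delta_x$ and the goodness of annuli depend only on nearby pins, so Corollary~\ref{cor:good} and Lemma~\ref{lem:second} apply to $Y_u$. Let $\eta$ be a small absolute constant, and take $M,K$ from Corollary~\ref{cor:good}. ``Good'' means $M$-good.

\medskip\noindent\textbf{The bound on $\Delta$.}
Consider the annuli $\La_{8\rho_i}(x)\setminus\La_{\rho_i}(x)$, where $\rho_i=16^{-i}\rho_0\ge Kr$ and $i\ge1$. By (F2), each is bad with probability at most $C\eta$, given the edges in the smaller ones and inside them. Take $g$ from Lemma~\ref{lem:contract} with $\gamma=1$. Let $\bar\kappa_x=\delta_x(\rho_i)$, where $i$ is the index of the $g$-th good annulus, and let $\bar\kappa_x=1$ if there is no such index. Then $\kappa_x(\rho_0)\le\bar\kappa_x$, and $\bar\kappa_x$ does not depend on whether $B_x$ is hidden. Hence
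\[
\E\Delta\le\sum_{x\in r\Z^2\cap\La_{2\ell}}\E\big[\bar\kappa_x^2\,\IND\{\bar\kappa_x>\theta\}\big].
\]
For small $\eta$ we have $\E\bar\kappa_x^2\le C\sum_i10^{-6i}\,\E\delta_x(\rho_i)^2+C(j)8^{-J}$. By Lemma~\ref{lem:second}, $\sum_x\E\delta_x(\rho_i)^2\le C(\ell/\rho_i)^2$. So $\E\Delta\le C(j)$. Also, by Lemma~\ref{lem:contract}, the event $\bar\kappa_x>\theta$ forces all but $C(\theta)$ of the annuli to be bad. So $\E\Delta\le C(j,\theta)4^J8^{-J}$. Dominated convergence gives the claim.

\medskip\noindent\textbf{Exponential moments.}
For a dyadic square $Q$ of side $\rho\ge r$, let
\[
W_Q=\sum_{x\in Q\text{ hidden}}\psi(\delta_x(\rho)).
\]
Each block is hidden with probability at most $\theta$, so $\E W_Q\le C$ by Lemma~\ref{lem:second}. We shall construct a variable $W_Q^*$, determined within distance $40\rho$ of $Q$, such that
\begin{equation}\label{eq:expmoment}
W_Q\le W_Q^*,\qquad\sum_{x\in Q\text{ hidden}}\psi(\kappa_x(\rho))\le W_Q^*,\qquad\E e^{2\lambda W_Q^*}\le C_1,
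\end{equation}
with absolute constants $\lambda,C_1>0$.

This implies the bound on $\Gamma$. Fix a dyadic square of side $\rho_0$. We can cover $\La_{2\ell}$ by $Cj$ dyadic squares $Q$, each with side between $\rho_{xy}/8$ and $\rho_{xy}$ for all $y\in Q$ and all $x$ in the fixed square. They split into $C$ classes, in each of which the neighborhoods of $100$ side lengths are disjoint. By (F2) and H\"older's inequality, $\E\exp(c\sum_QW_Q^*)\le C^j$. A union bound over the $C4^j$ choices of the fixed square gives $\Pr(\Gamma>Cj+t)\le c\,2^{-j}e^{-ct}$, as required.

To prove~\eqref{eq:expmoment}, call a dyadic square of side $s$ \emph{good} if the annulus with radii $2s$ and $16s$ about its center is good. View the dyadic subsquares of $Q$ as a tree with root $Q$, and count each square among its own ancestors. Let $\gamma$ be a small absolute constant. By Lemma~\ref{lem:contract}, there is $g$ such that
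\begin{equation}\label{eq:gain}
\max\{\delta_x(\rho),\kappa_x(\rho)\}\le\gamma\,\delta_x(s)
\end{equation}
whenever $x$ lies in a subsquare of side $s$ with at least $g$ good ancestors. Let $m$ be a constant much larger than $g$. A \emph{witness} for a square is a descendant $m$ generations below it, of side at least $Kr$, with fewer than $g$ good ancestors. Let $\cT$ consist of $Q$ and all squares that have a witness. It is a subtree.

\emph{The tree $\cT$ is small.} Fix a subtree $t\ne\{Q\}$ with $b$ leaves, and choose a candidate witness for each leaf. There are $4^{mb}$ choices. Adding the paths to the candidates gives a tree with $n=|t|+mb$ nodes. If the candidates are witnesses, at most $gb$ of these nodes are good.

Let $P$ be the set of centers of the $b$ candidates. Call a node of side $s$ \emph{crowded} if it contains a point of $P$ that has another point of $P$ at distance between $s/100$ and $100s$. There are at most $Cb$ crowded nodes. To see this, let $\nu(s)$ be the largest size of an $s$-separated subset of $P$. Take a constant fraction of the crowded nodes of side $s$, at mutual distances at least $10^4s$. Near each of them, a largest $10^3s$-separated set has at most one point, and we may replace it by two. So the number of crowded nodes of side $s$ is at most $C(\nu(s/100)-\nu(10^3s))$. The sum over dyadic $s$ telescopes.

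For large $m$, at least $n/2$ nodes are therefore bad and not crowded. The annulus of such a node stays away from the annuli of all nodes that are smaller by a factor $1000$. So a constant fraction of these annuli are separated enough for (F2). A union bound over the candidates and the set of bad nodes gives
\[
\Pr(\cT=t)\le4^{mb}\,2^n(C\eta)^{cn}\le10^{-5|t|}
\]
if $\eta$ is small. The constants $c,C$ here do not depend on $g$ or $m$. There are at most $16^k$ subtrees with $k$ nodes, so
\begin{equation}\label{eq:peierls}
C_1:=4+\sum_{k\ge2}16^k10^{-5k/2}4^k\ \ge\ \sum_t\Pr(\cT=t)^{1/2}4^{|t|}.
\end{equation}

\emph{A cover of $Q$.} Let $U_k$ be the union of the subsquares of generation $k$ within ten side lengths of a node of $\cT$ of generation $k$. Cover $U_k\setminus U_{k+1}$ by squares of generation $k+1+m$. This gives a cover of $Q$ by at most $C4^m|\cT|$ squares. The distance from $U_{k+1}$ to $Q\setminus U_k$ is at least $2^{-k}\rho$. So the cover splits into an absolute number $n_1$ of classes, in each of which the neighborhoods of four side lengths are disjoint. We take $\gamma=1/(4n_1)$.

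No square of the cover is a witness, because its ancestor of generation $k+1$ is not in $\cT$. So either it has $g$ good ancestors, or its side is less than $Kr$ and it contains at most $K^2$ block centers. Since $\psi(\gamma t)\le\gamma\psi(t)$, the first two inequalities in~\eqref{eq:expmoment} follow from~\eqref{eq:gain} with
\[
W_Q^*=\gamma\sum_{Q'}W_{Q'}+CK^24^m|\cT|,
\]
where $Q'$ runs over the squares of the cover with side at least $Kr$.

\emph{Induction on the side of $Q$.} Suppose that $\E e^{\lambda W_{Q'}}\le1+\eps_1$ for all smaller squares. For the cover belonging to a fixed tree $t$, H\"older's inequality and (F2) give
\[
\E\exp\Big(4\lambda\gamma\sum W_{Q'}\Big)\le(1+C\eps_1)^{C4^m|t|}\le4^{|t|}
\]
if $\eps_1$ is small. For small $\lambda$, Cauchy-Schwarz and~\eqref{eq:peierls} now give $\E e^{2\lambda W_Q^*}\le C_1$. Since $e^t-1\le\sqrt t\,e^t$, we get $\E e^{\lambda W_Q}-1\le(\lambda C_1\E W_Q)^{1/2}\le\eps_1$ for small $\lambda$. This closes the induction. \qed

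\section{The influence of a block: proof of Lemma~\ref{lem:second}}\label{sec:second}

We use two facts that hold in every network. They are proved in Section~\ref{sec:fermions}.

\begin{lemma}[Sum rule]\label{lem:sumrule}
If $\La_R(e)$ is clear, then $\sum_{f\notin\La_R(e)}\cov(\omega_e,\omega_f)^2\le C/R^2$.
\end{lemma}

\begin{lemma}\label{lem:harnack}
Let $e$ be an active edge.
\begin{enumerate}
\item[(a)] Let $\rho\le5R$, and let $e$ be at distance at least $R$ from $\La_{2\rho}(x)$. If the $R/2$-neighborhoods of $e$ and of $\La_{2\rho}(x)\setminus\La_\rho(x)$ are clear, then $D_e(\La_\rho(x))\le C\rho/R^2$.
\item[(b)] There is an absolute constant $K_0$ such that the following holds for every $\eta>0$ and $\rho\ge C(\eta)$. If $\La_{K_0\rho}(x)$ is clear and does not contain $e$, then
\[
D_e(\La_\rho(x))\le C(\eta)\,\rho\avg_{f\in\La_\rho(x)}\cov(\omega_e,\omega_f)+\eta\,D_e(\La_{K_0\rho}(x)).
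\]
\end{enumerate}
\end{lemma}

We first bound the influence of the blocks on one distant edge. Then we replace that edge by the whole exterior of a box.

\subsection{Influence on a distant edge}

\begin{lemma}\label{lem:edge}
Let $R/r$ exceed a large constant, and let $\La_{300R}\subset\Omega$. Suppose that all blocks of the pattern are centered in $\La_{3R}$, and that $e\in\La_{50R}\setminus\La_{15R}$. Then, in the network $Y$,
\[
\sum_{x\in r\Z^2\cap\La_R}\E\,D_e(\La_r(x))^2\le C/R^2.
\]
\end{lemma}
\begin{proof}
Let $s$ be a large constant multiple of $r$, chosen below. Put $d_x(\rho)=(\E D_e(\La_\rho(x))^2)^{1/2}$, and let $\|d(\rho)\|$ be the $\ell^2$ norm over $x\in s\Z^2\cap\La_{4R}$. It suffices to show that $\|d(s)\|\le C/R$.

\emph{Step 1: large boxes are controlled by small ones.}
Take $M,K$ from Corollary~\ref{cor:good} for a small constant $\eta$, and let $\rho\ge s\ge Kr$. If $\La_{8\rho}(x)\setminus\La_\rho(x)$ is $M$-good, then Lemma~\ref{lem:infl}(c) gives
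\begin{equation}\label{eq:goodcase}
D_e(\La_\rho(x))\le M\big(|\cov(\omega_e,O\mid Y)|+|\cov(\omega_e,O^*\mid Y)|\big).
\end{equation}
By Lemma~\ref{lem:infl}(b), this is at most $2M\sum_yD_e(\La_s(y))$, with $y\in s\Z^2\cap\La_{5\rho}(x)$. If the annulus is bad, we use the bound $D_e(\La_{20\rho}(x))$. This variable is determined outside $\La_{19\rho}(x)$, while badness is determined inside $\La_{9\rho}(x)$. By (F2),
\[
d_x(\rho)\le2M\sum_{y\in s\Z^2\cap\La_{5\rho}(x)}d_y(s)+C\sqrt\eta\,d_x(20\rho).
\]
Fix $\eta$ so that $C\sqrt\eta\le20^{-3}$. Iterate from $\rho=20s$ until $\rho$ first exceeds $R/100$. By Lemma~\ref{lem:harnack}(a), $D_e(\La_{5R})\le C/R$, so the last term is at most $C(s/R)^3/R$. The same lemma gives $d_y(s)\le Cs/R^2$ for $y\in\La_{5R}\setminus\La_{4R}$. The $i$-th sum over $y$ has $C20^{2i}$ terms and weight $C20^{-3i}$. Therefore
\begin{equation}\label{eq:doubling}
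\|d(20s)\|\le C_2\big(\|d(s)\|+1/R\big),
\end{equation}
where $C_2$ does not depend on the ratio $s/r$.

\emph{Step 2: small boxes are controlled by active edges.}
Let $G_x^2=\E\sum_{f\in\La_{5s}(x)}\cov(\omega_e,\omega_f\mid Y)^2$. We claim that, for a suitable constant $s/r$,
\begin{equation}\label{eq:base}
d_x(s)\le CG_x+d_x(20s)/(2C_2).
\end{equation}
Apply Corollary~\ref{cor:good} again, with a smaller $\eta$, so that the bad event for $\rho=s$ contributes at most $d_x(20s)/(4C_2)$. This fixes a new value of $M$ and the ratio $s/r$. By~\eqref{eq:goodcase}, it remains to bound $\cov(\omega_e,O\mid Y)$; the event $O^*$ is handled in the same way.

Let $t=\lfloor\eps r\rfloor$ for a small constant $\eps$. Obtain $Y'$ from $Y$ by adding $t$ to the size of each revealed block centered in $\La_{5s}(x)$, and reading the extra edges. With $\xi=\Pr(O\mid Y')-\Pr(O\mid Y)$,
\begin{equation}\label{eq:layer}
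|\cov(\omega_e,O\mid Y)|\le\E\big[\,|\cov(\omega_e,O\mid Y')|\ \big|\ Y\big]+D_e(\La_{20s}(x))\,\E[\,|\xi|\mid Y].
\end{equation}
Write $D=D_e(\La_{20s}(x))$. Then $\E[D^2\xi^2]=\E[D^2\Pr(O\mid Y')^2]-\E[D^2\Pr(O\mid Y)^2]$. The two terms average the same function of the sizes, with values in $[0,\E D^2]$, under two laws at total variation distance at most $C\eps(s/r)^2$. So the last term of~\eqref{eq:layer} has $L^2$ norm at most $C\sqrt\eps\,(s/r)\,d_x(20s)$. This is small enough once $\eps$ is small.

Every edge of $\La_{4s}(x)$ that is active in $Y'$ is a switch of a revealed block, or is at distance at least $t-2$ from all pins of $Y$. There are boundedly many such switches. Cover the other edges by boundedly many boxes $b$ of radius $t/(4K_0)$, whose $K_0$-fold enlargements are clear in $Y$. By Lemma~\ref{lem:infl}(b) and (a), the first term of~\eqref{eq:layer} is at most
\[
\sum_{\text{switches }f}D_e(\{f\})+\sum_bD_e(b),
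\]
computed in $Y$. Here $D_e(\{f\})\asymp\cov(\omega_e,\omega_f\mid Y)$. By Lemma~\ref{lem:harnack}(b) and Cauchy-Schwarz, each $D_e(b)$ has $L^2$ norm at most $C(\eta')G_x+\eta'd_x(20s)$ for any $\eta'>0$, provided $r$ is large. This proves~\eqref{eq:base}.

By the sum rule, $\sum_xG_x^2\le C/R^2$. Combining~\eqref{eq:doubling} and~\eqref{eq:base} gives $\|d(s)\|\le C/R+\|d(s)\|/2$.
\end{proof}

\subsection{Influence on the exterior}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
Let $m(R)$ be the supremum of the sum over patterns and over admissible $v$. It is bounded when $R/r$ is bounded, so let $R/r$ be large. Consider a box, say $\La_R$, with $\La_{300R}\subset\Omega$. Let $Y^{\rm in}$ be the environment in which only the blocks of the pattern centered in $\La_{3R}$ are revealed. For $x\in\La_R$, the variable $\delta_x(R)$ is a function of $Y^{\rm in}$. Put $S=\La_r(x)$.

Fix $\eta>0$ and take $M$ from Corollary~\ref{cor:good}. Given $Y^{\rm in}$, the annulus $\La_{80R}\setminus\La_{10R}$ is bad in $Y$ with probability at most $C\eta$. If it is good, Lemma~\ref{lem:infl}(c) gives $\delta_x(100R)\le M(D_O(S)+D_{1-O^*}(S))$. By Lemma~\ref{lem:infl}(a),
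\begin{equation}\label{eq:outer}
\E[\delta_x(100R)\mid Y^{\rm in}]\le C\eta\,\delta_x(R)+M\big(D_O(S)+D_{1-O^*}(S)\big),
\end{equation}
where the influences, here and below, are computed in $Y^{\rm in}$.

Cover $\La_{40R}\setminus\La_{20R}$ by boundedly many boxes $b$ of radius $R/K_0$. Their concentric enlargements $b^+$ of radius $R$ are clear in $Y^{\rm in}$. By~\eqref{eq:split} and Lemma~\ref{lem:infl}(b), both influences in~\eqref{eq:outer} are at most $C\sum_b\sum_{f\in S}D_f^{(f)}(b)$. Apply Lemma~\ref{lem:harnack}(b) to each term, and use~\eqref{eq:split} again to sum over $f$. For any $\eta'>0$, this gives the bound
\[
C(\eta')\,a_x+C\eta'\sum_b\Xi(S,b^+),\qquad\text{where}\quad a_x=R\sum_b\avg_{e\in b}D_e(S).
\]
A clear annulus separates $S$ from $b^+$, so $\Xi(S,b^+)\le C$ by Lemma~\ref{lem:infl}(c). Since $b^+$ lies outside $\La_R(x)$, it follows that $\Xi(S,b^+)\le C\delta_x(R)$. With $\eta'=\eta/M$ we obtain
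\[
\E[\delta_x(100R)\mid Y^{\rm in}]\le C\eta\,\delta_x(R)+C(\eta)\,a_x.
\]
Now use $\delta_x(100R)^2\le\delta_x(100R)\delta_x(R)$ and sum over $x\in\La_R$. By Lemma~\ref{lem:edge}, $\sum_x\E a_x^2\le C$. A box of radius $100R$ is covered by boundedly many boxes of radius $R$, so
\[
m(100R)\le C\eta\,m(R)+C(\eta)\sqrt{m(R)}.
\]
For small $\eta$ this implies that $m$ is bounded.
\end{proof}

\section{Fermionic estimates}\label{sec:fermions}

In this section we prove Lemmas~\ref{lem:sumrule} and~\ref{lem:harnack}. The formalism is that of~\cite{Smirnov,CS,Chelkak}. We derive the identities we need, so that their signs can be checked in the presence of pins.

\subsection{The two-point function}

By adding edges pinned closed, we may assume that $\Omega$ is a box, which we regard as a graph on the sphere. A \emph{corner} is an incident vertex-face pair $(v,u)$. We draw it as an arc of the medial graph, oriented counterclockwise around $v$. At each edge $e$ there are two incoming corners $c_1,c_2$ and two outgoing corners $c_1',c_2'$, where $c_i$ and $c_i'$ share a vertex. In the loop representation of $\omega$, the corner $c_i$ turns left into $c_i'$ if $e$ is closed, and right into $c_{3-i}'$ if $e$ is open.

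Choose a continuous square root of the direction along each corner. Give a turn the sign $+1$ if continuing the square root through the turn yields the chosen one, and $-1$ otherwise. The product of the signs around a simple loop is $-1$, since the direction turns by $\pm2\pi$. The product of the four signs at an edge is also $-1$.

Give each edge an angle $\vartheta_e\in[0,\pi/2]$ and the weight $p_e/(1-p_e)=2t_e/(1-t_e)$, where $t_e=\tan(\vartheta_e/2)$. Closed, active and open edges have angles $0$, $\pi/4$ and $\pi/2$. Let $U(c',c)$ be the sign of the turn from $c$ to $c'$, times $\cos\vartheta_e$ for a left turn and $\sin\vartheta_e$ for a right turn. Then $U$ is orthogonal. As a function of one angle it is $U_0\exp(\vartheta_e\mathsf J_e)$, where $\mathsf J_e$ is a rotation by a right angle on the span of $c_1,c_2$ and vanishes on the other corners. This rotation orients that plane. Define the antisymmetric matrix
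\[
A=(I+U)(I-U)^{-1}=2(I-U)^{-1}-I.
\]
Let $A_{fe}$ be its $2\times2$ block between the incoming corners at $f$ and at $e$, in oriented bases. Write $A_{ee}=a_e\mathsf J_e$. Let $A_\omega$ be the matrix $A$ when all edges are pinned to $\omega$. Since each loop has sign $-1$, the entry $A_\omega(d,c)$ is the product of the signs from $c$ to $d$ if these are distinct corners on one loop, and $0$ otherwise.

\begin{lemma}\label{lem:fermion}
We have $A=\phi(A_\omega)$. For distinct active edges $e,f$, and absolute constants $k_1,k_2>0$ and $k_3$,
\[
a_e=k_1\phi(\omega_e)+k_3,\qquad\cov(\omega_e,\omega_f)=-k_2\det A_{fe}.
\]
\end{lemma}
\begin{proof}
Let $A_0$ be the matrix with $e$ closed, and let $a$ be the corresponding value of $a_e$. Write $t=t_e$ and $\mathsf J=\mathsf J_e$. From $\exp(\vartheta_e\mathsf J)=(I+t\mathsf J)(I-t\mathsf J)^{-1}$ we get
\[
I-U=2(A_0+I)^{-1}(I-tA_0\mathsf J)(I-t\mathsf J)^{-1}.
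\]
Since $\mathsf JA_0\mathsf J=-a\mathsf J$, this is invertible exactly when $1+ta\ne0$, and then
\begin{equation}\label{eq:rank2}
A=A_0+\frac t{1+ta}(A_0-I)\mathsf J(A_0+I).
\end{equation}
Suppose first that all other edges are pinned. Then $a\in\{0,\pm1\}$, and $a\ne0$ exactly when the endpoints of $e$ are connected. The value $-1$ is impossible, because $I-U$ is invertible at $t=1$. So $a$ is the indicator of that connection.

Now induct on the number of unpinned edges. By induction, $a$ is the probability that the endpoints of $e$ are connected when $e$ is closed. Hence $\phi(\omega_e)=t(1+a)/(1+ta)$. By~\eqref{eq:rank2}, $A$ is the mixture of its values at $t=1$ and $t=0$ with exactly this weight. So $A=\phi(A_\omega)$. Also~\eqref{eq:rank2} gives $a_e=(a-t)/(1+ta)$, which for fixed $t$ is an increasing affine function of $\phi(\omega_e)$.

Finally, differentiating the definition of $A$ gives
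\begin{equation}\label{eq:deriv}
\partial A/\partial\vartheta_f=-\tfrac12(A-I)\mathsf J_f(A-I)^{\top}.
\end{equation}
So $\partial a_e/\partial\vartheta_f=-\frac12\det A_{fe}$. The derivative of $\phi(\omega_e)$ in $\vartheta_f$ is a positive constant times $\cov(\omega_e,\omega_f)$.
\end{proof}

Call a real function $X$ on corners a \emph{solution at $f$} if $X=UX$ on the outgoing corners at $f$. The column of $A-I$ at an incoming corner of $e$ is a solution at every $f\ne e$. The four corners at $f$ are the sides of a quadrilateral in the vertex-face incidence graph, and these quadrilaterals tile the sphere. Since $U$ is orthogonal, such a column $X$ has a primitive $H$ on vertices and faces, with $H(v)-H(u)=X(c)^2$ for $c=(v,u)$.

The function $H$ satisfies the maximum principle away from $e$, whatever the pins (cf.~\cite{Chelkak}). By continuity it suffices to check this for angles in $(0,\pi/2)$. A maximum is attained at a vertex $v$. The signs around $v$ multiply to $-1$. So, unless $X$ vanishes around $v$, there is an edge $vv'$ at which the incoming value $x$ and the outgoing value $x'=x\cos\vartheta+y\sin\vartheta$ (with signs absorbed) satisfy $xx'\le0$ and are not both zero. Then $H(v')-H(v)=y^2-x'^2>0$. If $X$ vanishes around $v$, all its neighbors have the same value of $H$. Minima are treated dually.

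In a clear region, solutions are the s-holomorphic functions of~\cite{Smirnov,CS}: the four values at an edge are projections of one complex number. We use the following known facts about them.
\begin{itemize}
\item[(F4)] A solution is discrete harmonic on each of the four translation classes of corners. Uniformly bounded solutions on finer and finer lattices have locally uniform subsequential limits, which are holomorphic~\cite{CS}.
\item[(F5)] A solution on a clear box $\La_\rho(d)$ satisfies $X(d)^2\le C\rho^{-1}\operatorname{osc}_{\La_\rho(d)}H$~\cite[Theorem~3.12]{CS}.
\item[(F6)] There is a full-plane function $G_c$ with the same singularity as the column of $A-I$ at $c$, and $|G_c(d)|\le C/(1+|c-d|)$~\cite{HS}.
\end{itemize}

\begin{lemma}\label{lem:size}
Let $\La_\rho(c)$ be clear, and let $X$ be the column of $A-I$ at $c$. Then $|X-G_c|\le C/\rho$ on $\La_{\rho/2}(c)$. If $\La_{\rho'}(d)$ is clear and disjoint from $\La_{\rho/8}(c)$, then $X(d)^2\le C/(\rho\rho')$.
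\end{lemma}
\begin{proof}
Let $m$ be the maximum of $|X|$ on $\La_{\rho/2}(c)\setminus\La_{\rho/4}(c)$. By (F4), $|X-G_c|\le m+C/\rho$ on $\La_{\rho/2}(c)$. So, for a small constant $\eps$, the oscillation of $H$ on a contour at distance $\eps\rho$ from $c$ is at most $C\eps\rho\,(m^2+(\eps\rho)^{-2})$. By the maximum principle, the same bound holds on the whole exterior of the contour. By (F5), $m^2\le C\eps(m^2+(\eps\rho)^{-2})$. For small $\eps$ this gives $m\le C/\rho$. (For bounded $\rho$, use $|X|\le1$ and the quadrilateral at $c$ as the contour.) Thus $H$ has oscillation at most $C/\rho$ on the exterior, and (F5) gives the second claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sumrule}}

Let $X,X'$ be the columns of $A-I$ at the two incoming corners of $e$, and let $Z=X+iX'$. Define $\mathcal S(v)-\mathcal S(u)=Z(c)^2$, which is consistent as before. Let $f\ne e$ have angle $\vartheta$, and let $(x,y)$ be the incoming values of $Z$ at $f$ in an oriented basis. The outgoing values are $\pm(x\cos\vartheta+y\sin\vartheta)$ and $\pm(y\cos\vartheta-x\sin\vartheta)$. So the image under $\mathcal S$ of the quadrilateral of $f$ has diagonals
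\[
\cos\vartheta\,\big((y^2-x^2)\cos\vartheta-2xy\sin\vartheta\big)\quad\text{and}\quad-\sin\vartheta\,\big((y^2-x^2)\sin\vartheta+2xy\cos\vartheta\big).
\]
Its signed area is therefore
\[
\sin\vartheta\cos\vartheta\,(|x|^2+|y|^2)\,\im(\bar xy),
\]
up to a sign that is the same for all $f$. This vanishes if $f$ is pinned. If $f$ is active, $\im(\bar xy)$ equals $\det A_{fe}$ up to a fixed sign, and $|x|^2+|y|^2\ge2|\im(\bar xy)|$. By Lemma~\ref{lem:fermion} and FKG, all the areas have the same sign, and the area at $f$ is at least $c\cov(\omega_e,\omega_f)^2$ in absolute value.

Take a contour of $O(R)$ corners at distance about $R/3$ from $e$. The signed areas of the quadrilaterals outside it add up to the signed area enclosed by its image. By Lemma~\ref{lem:size}, $|Z|^2\le C/R^2$ on the contour. So the image has length at most $C/R$ and encloses area at most $C/R^2$. \qed

\subsection{Proof of Lemma~\ref{lem:harnack}}

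Take $x=0$. With $X,X'$ as above, put $B(d,d')=X(d)X'(d')-X'(d)X(d')$. We first show that, if $\La_{2\rho}\setminus\La_\rho$ is clear and $e$ is outside $\La_{2\rho}$, then
\begin{equation}\label{eq:DB}
D_e(\La_\rho)\le C\rho\max\{|B(d,d')|:d,d'\in\La_{7\rho/4}\setminus\La_{5\rho/4}\}.
\end{equation}
Let $\mathsf K=I-U$ and $\mathsf G=\mathsf K^{-1}$. Let $\mathsf G'$ be the same inverse after $\La_\rho$ is pinned open or closed. Let $\chi,\chi'$ denote multiplication by the indicators of $\La_{4\rho/3}$ and $\La_{5\rho/3}$. The two networks agree on the supports of $1-\chi$ and $1-\chi'$. Hence $(1-\chi)\mathsf G=\mathsf G'-\mathsf G'[\mathsf K,\chi]\mathsf G$ in the columns of $c_1,c_2$. Similarly $\mathsf G(1-\chi')=\mathsf G'+\mathsf G[\mathsf K,\chi']\mathsf G'$ in their rows. Since $(1-\chi')[\mathsf K,\chi]=0$, the block at $e$ satisfies
\[
\mathsf G'-\mathsf G=-\mathsf G\,[\mathsf K,\chi']\,\mathsf G'\,[\mathsf K,\chi]\,\mathsf G.
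\]
Each commutator has $O(\rho)$ nonzero entries, all bounded. By Lemma~\ref{lem:size}, the entries of $\mathsf G'$ between their supports are $O(1/\rho)$. The left side is antisymmetric, and antisymmetrizing the right side turns the two outer factors into a multiple of $B$. So $a_e$ changes by at most $C\rho\max|B|$. By Lemma~\ref{lem:fermion}, this proves~\eqref{eq:DB}.

In the setting of (a), Lemma~\ref{lem:size} gives $|X|,|X'|\le C/R$ on the annulus, and (a) follows.

For (b), let $\|B\|$ be the maximum of $|B|$ over $\La_{2\rho}\times\La_{2\rho}$. By~\eqref{eq:deriv}, $B(d,d')$ is a constant multiple of $\cov(\omega_e,A_\omega(d,d'))$. We may replace $A_\omega(d,d')$ by its conditional mean given the edges outside $\La_{20\rho}$. By Lemmas~\ref{lem:fermion} and~\ref{lem:size}, this mean is within $C/\rho$ of a deterministic number. It depends only on the partition of $\partial\La_{20\rho}$ induced from outside. Indeed, that partition fixes how the outer strands of the loops are paired, and the sign of each strand is then fixed because every simple loop has sign $-1$. For large $K_0$, Lemma~\ref{lem:connect} applies to $\La_{K_0\rho}\setminus\La_{20\rho}$. So
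\begin{equation}\label{eq:BD}
\rho\|B\|\le CD_e(\La_{K_0\rho}).
\end{equation}

We claim that, for every $\eta>0$ and all large $\rho$,
\[
\max_{\La_{7\rho/4}\times\La_{7\rho/4}}|B|\le C(\eta)\avg_{f\in\La_\rho}|\det A_{fe}|+\eta\|B\|.
\]
Together with~\eqref{eq:DB}, \eqref{eq:BD} and Lemma~\ref{lem:fermion}, this proves (b). If the claim fails, there are examples with $\rho\to\infty$ in which the average is $o(\|B\|)$ and the left side is at least $\eta\|B\|$. Let $|B|$ attain $\|B\|$ at $(d_0,d_1)$. The solutions $B(\cdot,d_0)/\|B\|$ and $B(\cdot,d_1)/\|B\|$ are bounded by $1$ on $\La_{2\rho}$, and their antisymmetric product is $\pm B/\|B\|$. Rescale by $\rho$. By (F4), they converge along a subsequence to holomorphic functions $F_0,F_1$ on $(-2,2)^2$. The assumption on the average gives $\im(\bar F_0F_1)=0$ on $(-1,1)^2$. So either $F_0=0$, or $F_1/F_0$ is real-valued and hence constant. In both cases $F_0$ and $F_1$ are linearly dependent over $\mathbb R$. Thus $B/\|B\|\to0$ on compact sets, a contradiction. \qed

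\section{Switches create circuits: proof of Lemma~\ref{lem:switch}}\label{sec:switch}

We treat open circuits. The event $A_4$ is self-dual, so the same proof applies to dual circuits. We take $x=0$, and let
\[
\mathcal R_0=[-1.9\rho,1.9\rho]\times[1.2\rho,1.5\rho],\qquad\mathcal R_1=[-2\rho,2\rho]\times[1.1\rho,1.6\rho].
\]
In this section, clusters are those of $\omega$ restricted to $\mathcal R_1$. A \emph{link} between two clusters is a closed switch that joins them and is at distance at least $\rho/20$ from $\partial\mathcal R_1$. The plan is to find a short chain of clusters across $\mathcal R_0$ with many links between consecutive clusters, and then to open links one at a time.

The natural number of links at scale $s\ge r$ is $N(s)=s^2\pi_4(s)/(r^2\pi_4(r))$. By (F3), $c(s/s')^c\le N(s)/N(s')\le(s/s')^2$ for $s\ge s'$. By (F2) and (F3), for $|e-e'|\le s$,
\begin{equation}\label{eq:twopoint}
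\Pr\big(A_4(e,s)\cap A_4(e',|e-e'|/3)\big)\le C\pi_4(s)\,\pi_4(|e-e'|).
\end{equation}
Consider the marked edges in a box of radius $s$ that have four arms to distance $s/3$. Summing~\eqref{eq:twopoint}, the expected number of ordered pairs of them within distance $s'\in[r,2s]$ is at most
\begin{equation}\label{eq:pairs}
CN(s)N(s').
\end{equation}

\subsection{Large clusters that come close have many links}

\begin{lemma}\label{lem:rich}
For all $\eta>0$ and $a\in(0,10^{-3})$ there are $a',b>0$ such that the following holds with probability at least $1-\eta$ when $\rho/r$ is large. Any two clusters of diameter at least $a\rho$ that both come within distance $a'\rho$ of a point of $\mathcal R_0$ have at least $bN(\rho)$ links.
\end{lemma}
\begin{proof}
\emph{Gates.} Let $\mathsf A$ be a large constant. For a center $v$ and a radius $s$, follow all interfaces that start on $\partial\La_{\mathsf As}(v)$ inward, until they return to it or hit $\La_s(v)$. The unexplored component containing $\La_s(v)$ is a flower domain in the sense of~\cite{DM}. Call $(v,s)$ a \emph{gate} if exactly four interfaces hit $\La_s(v)$, at points at least $c(\mathsf A)s$ apart. The domain is then bounded by two open arcs and two dual arcs.

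If at least four interfaces cross the annulus but $(v,s)$ is not a gate, then either there are six alternating arms, or two endpoints are close. The latter gives three arms in a half-plane. By (F3), for small $c(\mathsf A)$ the total probability is at most $C\mathsf A^{-2-c}$.

Let $s_i=a\rho(4\mathsf A)^{-i-1}$ for $1\le i\le m$, and let $a'\rho=s_m/10$. At scale $s_i$ we use only centers in a grid of mesh $s_i/10$. Suppose that two clusters are as in the statement. Then for each $i$, at least four interfaces cross the annulus about the nearest center. By (F2) and a union bound over the finest grid, the probability that, for some such pair, fewer than $c'm$ of these $m$ annuli are gates is at most
\[
Ca^{-2}(4\mathsf A)^{2m+2}\,2^m\,(C\mathsf A^{-2-c})^{(1-c')m}.
\]
Fix $c'$ small and $\mathsf A$ large, so that this tends to $0$ as $m\to\infty$. In each of these gates, the two open arcs belong to the two clusters.

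\emph{A gate is rich with positive probability.} Condition on a gate $(v,s)$ and on all edges outside its domain. Let $Z$ be the number of closed switches in $\La_{s/2}(v)$ whose opening would join the two open arcs inside the domain, with $Z=0$ if the arcs are already joined there. Each edge of $\La_{s/2}(v)$ is closed and pivotal in this sense with probability at least $c\pi_4(s)$. This is the usual gluing argument: land its four arms in prescribed intervals by (F3), and extend them to the four arcs by (F1).

A marked pivotal edge $e$ fails to be a switch only if $A_4(e',|e-e'|/3)$ holds for another marked edge $e'$ of its block. By~\eqref{eq:twopoint}, this removes a fraction at most $C\eps_0$ of the first moment. We fix $\eps_0$ so that this fraction is at most $1/2$. Then $\E Z\ge cN(s)$, while $\E Z^2\le CN(s)^2$ by~\eqref{eq:pairs}. So $Z\ge cN(s)$ with probability at least $c$. By~\eqref{eq:pairs} again, it is unlikely that half of these switches lie in one box of radius $\eps s$ when $\eps$ is small. Hence there are constants $c_3,\eps>0$ such that the gate is \emph{rich} with conditional probability at least $c_3$. Here rich means that the open arcs are not joined inside the domain, and that at least $c_3N(s)$ of these switches lie outside any given box of radius $\eps s$.

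\emph{Counting.} Choose $b$ with $bN(\rho)\le c_3\min_iN(s_i)$. Call a gate $(v,s_i)$ \emph{poor} if the following holds for the configuration outside its domain. Its open arcs belong to distinct clusters that reach distance $a\rho/4$ from $v$, and these clusters have fewer than $bN(\rho)$ links outside $\La_{2\mathsf As_i}(v)$. Being poor does not depend on the edges or marks in the domain. Therefore
\[
c_3\,\E[\#\text{poor gates}]\le\E[\#\text{gates that are poor and rich}].
\]
A given pair of clusters has at most $C$ gates that are both poor and rich. Indeed, all but fewer than $bN(\rho)$ of its links then lie in $\La_{2\mathsf As_i}(v)$, while no box of radius $\eps s_i$ has this property. This determines $i$ and $v$ up to $C$ choices. By (F1), the expected number of pairs of clusters of diameter at least $a\rho/8$ is at most $C(a)$. So the expected number of poor gates is at most $C(a)$, whatever $m$ is.

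Outside the exceptional event of the first step, a pair that violates the lemma produces $c'm$ poor gates. This has probability at most $C(a)/m$. Take $m$ large.
\end{proof}

\subsection{Opening the links}

By Menger's theorem, the least number of closed edges on a lengthwise crossing of $\mathcal R_0$ equals the largest number of edge-disjoint dual crossings in the other direction. This number has an exponential tail, by (F1) applied after each successive leftmost dual crossing. So there is $k=k(\eta)$ such that, with probability at least $1-\eta/4$, some crossing path meets at most $k$ clusters.

Choose $10^{-3}>a_0>a_1>\dots>a_{k+1}$ as follows. Given $a_i$, apply Lemma~\ref{lem:rich} with $a=a_i$ and failure probability $\eta/(4k+4)$, and let $a_{i+1}=a'/(4k)$. For some $i\le k$, none of the clusters on the path has diameter in $[a_{i+1}\rho,a_i\rho)$. Discard those with diameter less than $a_{i+1}\rho$. Consecutive remaining clusters are close enough for Lemma~\ref{lem:rich} to apply, and the first and last come close to the two ends of $\mathcal R_0$.

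Thus there are $a,b>0$, depending only on $\eta$, for which the following event $E_i$ has probability at least $1-\eta/2$ when $i=k$:
\begin{quote}
there is a sequence of at most $i+1$ clusters of diameter at least $a\rho$, such that the first reaches abscissa $-1.8\rho$, the last reaches abscissa $1.8\rho$, and consecutive ones have at least $bN(\rho)$ links.
\end{quote}
Let $q_i=\E[h\IND_{E_i}]$, so that $q_k\ge\eta/2$. On $E_i\setminus E_{i-1}$ there are at least $bN(\rho)$ links whose opening produces a configuration in $E_{i-1}$. Here we use that the set of switches does not change. Opening a link lowers $h$ and the probability of the configuration by bounded factors. In the new configuration, the opened edge is one of the marked edges of $\mathcal R_1$ with four arms to distance $a\rho/3$. Their number $Z'$ satisfies $\E Z'^2\le C(a)N(\rho)^2$ by~\eqref{eq:pairs}. Counting the pairs of configurations in two ways gives
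\[
bN(\rho)\,(q_i-q_{i-1})\le C\,\E[h\IND_{E_{i-1}}Z']\le C(a)N(\rho)\sqrt{q_{i-1}}.
\]
So $q_{i-1}\ge c(\eta)q_i^2$, and hence $q_0\ge c(\eta)$.

The event $E_0$ is an open crossing of $\mathcal R_1$ from abscissa $-1.8\rho$ to $1.8\rho$. It is increasing, so $h\IND_{E_0}$ again satisfies the hypothesis of Lemma~\ref{lem:switch}. Repeat the argument for the three rotations of $\mathcal R_1$ by right angles. The four crossings together contain an open circuit in $\La_{2\rho}\setminus\La_\rho$. This proves Lemma~\ref{lem:switch}. \qed

\end{document}
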